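\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,booktabs,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{fact}[equation]{Fact}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator\cind{c-Ind}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Irr{Irr}
\DeclareMathOperator\Nrd{Nrd}
\DeclareMathOperator\Sc{Sc}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Spin{Spin}
\DeclareMathOperator\Mat{Mat}
\newcommand\bbC{\mathbb{C}}
\newcommand\bbF{\mathbb{F}}
\newcommand\bbG{\mathbb{G}}
\newcommand\bbQ{\mathbb{Q}}
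\newcommand\bbZ{\mathbb{Z}}
\newcommand\fs{\mathfrak{s}}
\newcommand\eq{/\!\!/}
\newcommand\Xnr{X_{\mathrm{nr}}}
\newcommand\mathdef{\textsf}

\title[The extended quotient conjecture for split groups]
{Anticommuting intertwining operators and\\ the extended quotient conjecture for split $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aubert--Baum--Plymen--Solleveld conjectured that every Bernstein component of a split reductive $p$-adic group is an extended quotient of a torus by a finite group. We disprove this conjecture for the simply connected groups of types $E_7$ and $E_8$ and for infinitely many spin groups, over every $p$-adic field with $p$ odd. For each of these groups we use a binary code to construct a unitary supercuspidal representation of a Levi subgroup whose parabolic induction is twice an irreducible representation. In particular, the cocycle on the Knapp--Stein $R$-group can be nontrivial for a split group. We also show that the resulting Bernstein block is not Morita equivalent to any extended affine Hecke algebra.
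\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Extended quotients}
Let $F$ be a $p$-adic field and let $\eta$ be a ramified quadratic character of $F^\times$. The unramified twists of $\eta$ form a torus $\bbC^\times$, and each point $z$ of this torus gives a principal series representation of $\SL_2(F)$. The representations at $z$ and $z^{-1}$ are isomorphic. They are irreducible unless $z=\pm1$, in which case there are two distinct constituents. The irreducible representations that arise are thus parameterized by the quotient of $\bbC^\times$ by inversion, with each fixed point counted once for every conjugacy class of its stabilizer.

This way of counting makes sense for any action of a finite group $W$ on an affine variety $T$. The result is the \mathdef{extended quotient}
\[
T\eq W := \{(w,t)\in W\times T : wt=t\}/W,
\]
where $W$ acts on itself by conjugation. It contains the ordinary quotient $T/W$ as an open and closed subvariety.

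Now let $G$ be a connected reductive $F$-group. Bernstein partitioned the irreducible smooth representations of $G(F)$ into sets $\Irr^\fs(G)$ indexed by the inertial classes $\fs$ of pairs $(M,\sigma)$, where $M$ is a Levi subgroup and $\sigma$ is an irreducible supercuspidal representation of $M(F)$. The unramified twists of $\sigma$ form a complex torus $T^\fs$, on which a finite group $W^\fs$ acts, and supercuspidal support is a surjection
\[
\Sc\colon \Irr^\fs(G)\longrightarrow T^\fs/W^\fs
\]
with finite fibers. Aubert--Baum--Plymen \cite{ABP07} proposed that the example above is typical. The following is part of the conjecture as they later formulated it with Solleveld \cite{ABPS14}.

\begin{conjecture}[Aubert--Baum--Plymen--Solleveld]\label{conj}
If $G$ is split, then for every $\fs$ there is a bijection $\mu\colon T^\fs\eq W^\fs\to\Irr^\fs(G)$ such that $\Sc\circ\,\mu$ is a finite morphism of varieties.
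\end{conjecture}

The full conjecture describes this morphism by correcting cocharacters and makes further predictions about temperedness and $L$-packets. We will not need these refinements. Positive results include the case of $\GL_n$, due to Brodzki--Plymen \cite{BP02}, the principal series of split groups under mild hypotheses on $p$ \cite{ABPS17c}, and split classical groups, due to Moussaoui \cite{Mou17}.

For nonsplit groups, such as inner forms of $\SL_n$, the extended quotient must be twisted by $2$-cocycles on the stabilizers \cite{ABPS17b}. A twisted conjecture for all $G$ was formulated in \cite{ABPS17a}, and Solleveld constructed the corresponding bijections \cite[Theorem~E]{Sol22}. His theorem does not say whether the cocycles can be dispensed with when $G$ is split. We show that they cannot.

For the rest of the paper, $p$ is odd and $G$ is a split simply connected $F$-group of one of the types
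\begin{equation}\label{types}
E_7,\qquad E_8,\qquad B_n\ \ (n\geq7\text{ odd}),\qquad D_n\ \ (n\geq8\text{ even}).
\end{equation}
The last two families are the groups $\Spin_{15},\Spin_{16},\Spin_{19},\Spin_{20},\dots$. Since $E_8$ is on the list, the failure is not caused by a disconnected center.

\begin{theorem}[Theorems \ref{thm:quotient} and \ref{thm:morita}]\label{intro:block}
There is an inertial class $\fs$ for $G$ with the following properties.
\begin{enumerate}
\item The set of points of $T^\fs/W^\fs$ with more than one preimage under $\Sc$ is not closed. Consequently, Conjecture~\ref{conj} is false for $\fs$.
\item The Bernstein block of $\fs$ is not equivalent to the category of modules over any extended affine Hecke algebra.
\end{enumerate}
\end{theorem}

The second part contrasts with Heiermann's description of the blocks of symplectic and orthogonal groups by such algebras \cite{Hei11}. We do not decide Conjecture~\ref{conj} for $F_4$, $E_6$, or the remaining spin groups, and our construction does not apply when $p=2$.

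\subsection{Cocycles on \texorpdfstring{$R$}{R}-groups}
When $\sigma$ is unitary, the endomorphism algebra of its normalized parabolic induction $I_P(\sigma)$ is a twisted group algebra of the Knapp--Stein $R$-group of $\sigma$ \cite[\S2]{Art93}. The twisting cocycle is trivial when $\sigma$ is generic, by uniqueness of Whittaker models (cf.\ \cite{Key87}), and it is trivial for split symplectic and special orthogonal groups \cite{Her93}. It can be nontrivial for inner forms of $\SL_n$ \cite{CL14}. We deduce Theorem~\ref{intro:block} from what is, to our knowledge, the first nontrivial example for a split group.

\begin{theorem}[Proposition \ref{prop:reducibility} and Theorem \ref{thm:existence}]
There are a parabolic subgroup $P$ of $G$, with Levi factor $M$ of corank two, and an irreducible unitary supercuspidal representation $\sigma$ of $M(F)$ such that the stabilizer of $\sigma$ in $N_G(M)(F)/M(F)$ is $(\bbZ/2\bbZ)^2$ and
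\[
I_P(\sigma)\simeq\Pi\oplus\Pi
\]
with $\Pi$ irreducible.
\end{theorem}

The closest earlier result that we know is that of Adler--Fintzen--Ohara \cite{AFO}, who found a nontrivial cocycle in the Hecke algebra of a depth-zero type for a quasi-split group. Their block lies in the principal series, so its supercuspidal supports are generic and its $R$-group cocycles are trivial. Related failures of multiplicity one in the Clifford theory of supercuspidal representations were found by Adler--Prasad \cite{AP19} and Kaletha \cite{Kal}.

Our cocycle has the same origin as those in \cite{CL14,ABPS17b}, namely Labesse and Langlands's observation \cite{LL79} that an irreducible representation of the unit group of a quaternion division algebra can restrict to the norm-one subgroup with multiplicity two. The problem is to make this phenomenon visible in a split group.

To do so, we use a subgroup $\SL_2^n/C$ of maximal rank in $G$ and regard the finite group $C$ as a binary code. Galois cohomology lets us replace the factors indexed by any codeword with their anisotropic forms, without changing $G$. We then shrink two factors to split tori and most of the others to anisotropic tori. On the resulting group there is a depth-zero representation on which two commuting reflections act by anticommuting operators. The conditions needed for this are elementary conditions on the code, which we verify in Appendix~\ref{sec:tables}. Finally, Yu's construction \cite{Yu01} produces a supercuspidal representation of $M(F)$. It preserves the anticommutation because the Weil representations that it introduces have odd dimension.

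Section~\ref{sec:operators} relates this sign to reducibility, Section~\ref{sec:construction} constructs $\sigma$, and Section~\ref{sec:block} studies its Bernstein block.

\subsection{Notation}
The field $F$ is a finite extension of $\bbQ_p$ with residue field of order $q$. As $p$ is odd, the characters of $F^\times/F^{\times2}$ form a group of order four. We fix generators $\eta_1,\eta_2$ of this group and let $K_1,K_2$ be the corresponding quadratic extensions of $F$. The index $k$ always ranges over $\{1,2\}$.

We write $D$ for the quaternion division algebra over $F$. If $B$ is a quaternion algebra or a quadratic \'etale algebra, then $\Nrd$ is its (reduced) norm and $B^1$ is the algebraic group of elements of norm one.

For a Levi subgroup $M$ of $G$, we put $W(M):=N_G(M)(F)/M(F)$ and write $\Xnr(M)$ for the torus of unramified characters of $M(F)$. Representations are smooth and, except in Section~\ref{sec:morita}, complex.

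\section{Commutators of intertwining operators}\label{sec:operators}
In this section we attach a sign to a supercuspidal representation that is fixed by two commuting reflections. We then determine how its parabolic induction decomposes when the sign is $-1$.

\subsection{The sign}
Let $\Gamma$ be a group with two commuting automorphisms $\theta_1,\theta_2$ of order at most two. Let $\pi$ be an irreducible representation of $\Gamma$ that satisfies Schur's lemma. We call $\pi$ \mathdef{invariant} if there are invertible operators $A_k$ on its space such that
\[
A_k\,\pi(g)\,A_k^{-1}=\pi(\theta_kg)\qquad(g\in\Gamma).
\]
The squares of the $A_k$ and their commutator are then scalars. Hence
\[
A_1A_2=c(\pi)\,A_2A_1
\]
for a sign $c(\pi)=\pm1$, which does not depend on the choice of the $A_k$.

\begin{lemma}\label{lem:sign}
Let $\pi$ and $\pi'$ be invariant representations of $\Gamma$.
\begin{enumerate}
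\item If $\pi\otimes\pi'$ is irreducible, then $c(\pi\otimes\pi')=c(\pi)c(\pi')$.
\item If $\pi$ has finite odd dimension, then $c(\pi)=1$.
\item Suppose that $\Gamma$ is an open subgroup of a reductive $p$-adic group $\Gamma'$ and that the $\theta_k$ extend to commuting involutions of $\Gamma'$. If $\cind_\Gamma^{\Gamma'}\pi$ is irreducible, then it is invariant and has sign $c(\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, use the tensor products of the operators. For the second, take determinants. For the third, use the operators that send a function $f$ to $g\mapsto A_kf(\theta_kg)$.
\end{proof}

\subsection{Background on intertwining operators}\label{sec:background}
Let $P$ be a parabolic subgroup of $G$ with Levi factor $M$, and let $\sigma$ be an irreducible unitary supercuspidal representation of $M(F)$. Let $\mathcal N_\sigma$ be the group of pairs $(n,A)$ in which $n\in N_G(M)(F)$ and $A$ is an invertible operator satisfying $A\sigma(m)A^{-1}=\sigma(nmn^{-1})$.

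By \cite[Theorem~2.1]{Art89}, there are normalized intertwining operators
\[
R_{Q'|Q}(\sigma\chi)\colon I_Q(\sigma\chi)\longrightarrow I_{Q'}(\sigma\chi)
\]
for all parabolic subgroups $Q,Q'$ with Levi factor $M$. They are rational in $\chi\in\Xnr(M)$, and they are regular and unitary at unitary $\chi$. They satisfy $R_{Q''|Q'}R_{Q'|Q}=R_{Q''|Q}$ and are compatible with conjugation by $N_G(M)(F)$.

Given $(n,A)\in\mathcal N_\sigma$, compose $R_{n^{-1}Pn|P}(\sigma\chi)$ with the map that sends a function $f$ to $g\mapsto Af(n^{-1}g)$. This gives an operator
\[
R(n,A;\chi)\colon I_P(\sigma\chi)\longrightarrow I_P(\sigma\cdot{}^n\chi),
\]
which scales linearly with $A$. The last two properties above imply that
\begin{equation}\label{eq:cocycle}
R(n,A;{}^{n'}\chi)\,R(n',A';\chi)=R(nn',AA';\chi);
\end{equation}
see \cite[\S2]{Art93}. We also need Harish-Chandra's commuting algebra theorem.

\begin{fact}[{\cite[Theorem~5.5.3.2]{Sil79}}]\label{fact:HC}
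The algebra $\End_{G(F)}(I_P(\sigma))$ is spanned by operators $R(n,A;1)$, one for each element of the stabilizer of $\sigma$ in $W(M)$.
\end{fact}

This algebra is semisimple because $I_P(\sigma)$ is unitary and of finite length.

\subsection{Reducibility}\label{sec:reducibility}
Suppose that we are given an $F$-homomorphism $\SL_2\times\SL_2\to G$ whose factors become, over $\overline F$, the homomorphisms attached to two orthogonal roots $\beta_1,\beta_2$. We assume that
\begin{enumerate}
\item[(R1)] the only roots in the plane spanned by $\beta_1$ and $\beta_2$ are $\pm\beta_1$ and $\pm\beta_2$, and
\item[(R2)] the orthogonal complement of this plane is spanned by roots.
\end{enumerate}
Let $M$ be the centralizer of the split torus generated by the coroots $\beta_1^\vee$ and $\beta_2^\vee$. It is a Levi factor of a parabolic $F$-subgroup $P$, and by (R2) this torus is its connected center. Each $\beta_k$ extends to an $F$-rational character of $M$.

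Let $n_k\in G(F)$ be the image of $\bigl[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr]$ in the $k$th factor and let $s_k$ be its class in $W(M)$. The elements $n_1$ and $n_2$ commute, and $n_k^2=\beta_k^\vee(-1)$ is central in $M$. So conjugation by $n_1$ and $n_2$ defines commuting involutions $\theta_1$ and $\theta_2$ of $M$.

\begin{definition}
An irreducible unitary supercuspidal representation $\sigma$ of $M(F)$ is \mathdef{anticommuting} if
\begin{enumerate}
\item it is invariant and $c(\sigma)=-1$, and
\item its central character $\omega$ satisfies $\omega\circ\beta_k^\vee=\eta_k$.
\end{enumerate}
\end{definition}

For real $t$, let $\chi_t:=|\beta_1|^{it}$. This unitary unramified character is fixed by $\theta_2$.

\begin{proposition}\label{prop:reducibility}
Let $\sigma$ be anticommuting.
\begin{enumerate}
\item The stabilizer of $\sigma$ in $W(M)$ is $\langle s_1,s_2\rangle$, and $I_P(\sigma)\simeq\Pi\oplus\Pi$ with $\Pi$ irreducible.
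\item For all sufficiently small $t\neq0$, the representation $I_P(\sigma\chi_t)$ is the sum of two nonisomorphic irreducible representations.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $W(M)$ acts faithfully on the plane spanned by the $\beta_k^\vee$. By (R1) it acts by signed permutations of these two coroots. An element that fixes $\sigma$ also fixes $\omega$, so it cannot exchange $\pm\beta_1^\vee$ with $\pm\beta_2^\vee$, because $\eta_1\neq\eta_2^{\pm1}$. The stabilizer is therefore $\langle s_1,s_2\rangle$.

By Fact~\ref{fact:HC}, the endomorphism algebra of $I_P(\sigma)$ has dimension at most four. Since $n_1n_2=n_2n_1$ and $A_1A_2=-A_2A_1$, equation \eqref{eq:cocycle} shows that its invertible elements $R(n_1,A_1;1)$ and $R(n_2,A_2;1)$ anticommute. The only noncommutative semisimple complex algebra of dimension at most four is $\Mat_2(\bbC)$. This proves the first part.

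The central character of $\sigma\chi_t$ pulls back along the two coroots to $\eta_1|\cdot|^{2it}$ and $\eta_2$. For small $t\neq0$ the square of the first of these is nontrivial. Hence the stabilizer of $\sigma\chi_t$ is $\langle s_2\rangle$, and the endomorphism algebra of $I_P(\sigma\chi_t)$ has dimension at most two.

This algebra contains $R(n_2,A_2;\chi_t)$, which depends continuously on $t$ in the compact picture. At $t=0$ this operator is not scalar, by the anticommutation, and so it is not scalar on the vectors fixed by some compact open subgroup. The same then holds for small $t$. Thus the algebra is $\bbC\times\bbC$.
\end{proof}

\section{Constructing anticommuting representations}\label{sec:construction}
In this section we show that $G$ has a Levi subgroup with an anticommuting representation. We begin with a single quaternion algebra, pass to a product of such algebras inside $G$, and end with Yu's construction.

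\subsection{Quaternion algebras}
The following lemma is the depth-zero case of a computation of Labesse and Langlands \cite{LL79}. We include the short proof.

\begin{lemma}\label{lem:quaternion}
Let $B$ be $\Mat_2(F)$ or $D$. There are an irreducible unitary depth-zero supercuspidal representation $\rho_B$ of $B^\times$ and invertible operators $U_1,U_2$ such that
\[
U_k\,\rho_B(g)\,U_k^{-1}=\eta_k(\Nrd g)\,\rho_B(g).
\]
The two operators commute if $B=\Mat_2(F)$ and anticommute if $B=D$.
\end{lemma}

\begin{proof}
Let $\eta_0$ be the unramified quadratic character of $F^\times$, let $\varepsilon$ be a ramified quadratic character, and let $E/F$ be the unramified quadratic extension. Choose a tame unitary character $\xi$ of $E^\times$ such that $\xi^{q-1}$ has order two on $\bbF_{q^2}^\times$. For instance, take there the $(q+1)/2$-th power of a faithful character. The Galois conjugate of $\xi$ is then
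\[
\bar\xi=\xi\cdot(\varepsilon\circ N_{E/F})\neq\xi.
\]

Suppose that $B=D$. The kernel of $\eta_0\circ\Nrd$ is $E^\times(1+\mathfrak p_D)$, and we let $\rho_D$ be induced from the character $\xi$ of this subgroup. It is irreducible and is the sum of two eigenlines, with characters $\xi$ and $\bar\xi$. Twisting by $\eta_0$ is realized by an operator acting on these lines by opposite signs. Twisting by $\varepsilon$ is realized by an operator that exchanges them. These two operators anticommute. As the commutator is an alternating bicharacter on $\langle\eta_0,\varepsilon\rangle\simeq(\bbZ/2\bbZ)^2$, it is also $-1$ on the pair $(\eta_1,\eta_2)$.

Suppose that $B=\Mat_2(F)$. Take the cuspidal representation of $\GL_2(\bbF_q)$ attached to $\xi$, extend it to $F^\times\GL_2(\mathfrak o_F)$ by letting $F^\times$ act through $\xi$, and let $\rho_B$ be its compact induction. The character $\eta_0\circ\det$ is trivial on the inducing subgroup. Twisting by $\varepsilon\circ\det$ replaces $\xi$ with $\bar\xi$, which gives the same representation. So the $U_k$ exist. They commute with the action of the upper unipotent subgroup and therefore act on the line of Whittaker functionals. It follows that their commutator, a scalar, is $1$.
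\end{proof}

\subsection{Frames and codes}\label{sec:frames}
Let $n$ be the rank of $G$. A \mathdef{frame} is a sequence $\alpha_1,\dots,\alpha_n$ of pairwise strongly orthogonal roots. It determines a homomorphism $\SL_2^n\to G$ whose kernel is a subgroup $C$ of $\mu_2^n$. We identify $\mu_2^n$ with $\bbF_2^n$ and its elements, the \mathdef{words}, with subsets of $\{1,\dots,n\}$. Thus a word $c$ lies in $C$ if and only if $\frac12\sum_{i\in c}\alpha_i^\vee$ lies in the coroot lattice. Let $C^\perp$ be the group of words that meet every word of $C$ in an even number of elements.

\begin{definition}
A \mathdef{pattern} consists of a frame, a partition $\{1,\dots,n\}=H\sqcup N\sqcup J_1\sqcup J_2$, elements $a_k\in J_k$, and a word $w\in C$, subject to the following conditions. Here $N$ may be empty, and we put $I:=H\cup N\cup\{a_1,a_2\}$.
\begin{enumerate}
\item[(P1)] The only roots in the span of $\{\alpha_i:i\in I\}$ are the $\pm\alpha_i$ with $i\in I$.
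\item[(P2)] The word $w$ contains $N$ and contains neither $a_1$ nor $a_2$.
\item[(P3)] The set $H\cup J_k$ contains exactly one nonzero word $u_k$ of $C^\perp$, and $a_k\in u_k$.
\item[(P4)] The set $u_1\cap u_2\cap w$ has odd cardinality.
\end{enumerate}
\end{definition}

Appendix~\ref{sec:tables} gives a pattern for each type in \eqref{types}. Fix one. By (P1), the group $\SL_2^I$ maps onto the derived subgroup of a Levi subgroup of $G$, and this derived subgroup is simply connected. Therefore
\begin{equation}\label{eq:noword}
\text{$I$ contains no nonzero word of $C$.}
\end{equation}
Let $B_i:=D$ if $i\in w$ and $B_i:=\Mat_2(F)$ otherwise.

\begin{lemma}
There is an $F$-embedding $\bigl(\prod_iB_i^1\bigr)/C\to G$ that becomes isomorphic over $\overline F$ to the inclusion of $\SL_2^n/C$.
\end{lemma}

\begin{proof}
By Kneser's theorems \cite{Kne65}, the connecting map $H^1(F,\SL_2^n/C)\to H^2(F,C)=C$ is bijective, and $H^1(F,G)$ is trivial. Twist the inclusion by a cocycle that maps to $w$. The source becomes $\bigl(\prod_iB_i^1\bigr)/C$, while the target remains isomorphic to $G$.
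\end{proof}

We treat this embedding as an inclusion. Choose subalgebras $E_i\subseteq B_i$ as follows:
\[
E_i=\begin{cases}
B_i&\text{if }i\in H\cup N,\\
F\times F\text{, the diagonal matrices,}&\text{if }i\in\{a_1,a_2\},\\
\text{a copy of }K_k&\text{if }i\in J_k\setminus\{a_k\}.
\end{cases}
\]
The second choice is possible by (P2), and the third because every quadratic extension of $F$ embeds in both quaternion algebras. Put
\[
M^0:=\Bigl(\prod_iE_i^1\Bigr)\Big/C.
\]
From now on, roots are taken with respect to a maximal torus of $M^0$.

The factors with indices $a_1$ and $a_2$ give a homomorphism $\SL_2\times\SL_2\to G$ with roots $\beta_k:=\alpha_{a_k}$. Condition (R1) follows from (P1), and (R2) holds because of the other $n-2$ roots of the frame. We thus have a Levi subgroup $M$ and involutions $\theta_k$ as in Section~\ref{sec:reducibility}. The group $M^0$ is contained in $M$. On it, $\theta_k$ exchanges the two coordinates of $E_{a_k}$ and is trivial on the other factors.

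\subsection{Depth zero}
The sign first appears on $M^0$.

\begin{proposition}\label{prop:depthzero}
There is an irreducible unitary depth-zero supercuspidal representation $\sigma^0$ of $M^0(F)$ that is invariant, has sign $-1$, and on which $\beta_k^\vee(x)$ acts by $\eta_k(x)$ for all $x\in F^\times$.
\end{proposition}

\begin{proof}
We obtain $\sigma^0$ by restriction from the group $\widetilde M:=\bigl(\prod_iE_i^\times\bigr)/C$. This group contains the split central torus $Z:=\bbG_{\mathrm m}^n/C$. By Hilbert's Theorem~90,
\[
\widetilde M(F)/Z(F)=(\widetilde M/Z)(F)=\prod_iE_i^\times/F^\times.
\]
So $\widetilde M(F)$ is generated by $Z(F)$ and the image of $\prod_iE_i^\times$, and these two subgroups intersect in the image of $(F^\times)^n$.

The reduced norms induce homomorphisms $\nu_i\colon\widetilde M(F)\to F^\times/F^{\times2}$. For a word $u$, put
\[
\eta_k^u:=\prod_{i\in u}\eta_k\circ\nu_i.
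\]
The isogeny $M^0\to\widetilde M/Z$ has kernel $\mu_2^n/C$. Its connecting map is the composite of $(\nu_i)_i$ with the projection
\[
(F^\times/F^{\times2})\otimes\bbF_2^n\longrightarrow(F^\times/F^{\times2})\otimes(\bbF_2^n/C)=H^1(F,\mu_2^n/C).
\]
It follows that $\widetilde M(F)/M^0(F)Z(F)$ is a finite abelian group whose characters are the
\begin{equation}\label{eq:characters}
\eta_1^{v_1}\eta_2^{v_2},\qquad v_1,v_2\in C^\perp.
\end{equation}

Define a representation $\tau=\bigotimes_i\tau_i$ of $\prod_iE_i^\times$ as follows. For $i\in H$ let $\tau_i=\rho_{B_i}$, as in Lemma~\ref{lem:quaternion}. For $i\in N$ let $\tau_i$ be the trivial representation, which is supercuspidal because $B_i=D$ by (P2). Let $\tau_{a_k}(x,y)=\eta_k(x)$. For $i\notin I$ let $\tau_i$ be a tame unitary character of $E_i^\times$. The signs $\tau_i(-1)$ of these last characters can be prescribed arbitrarily. By \eqref{eq:noword}, we can choose them so that $\tau$ is trivial on $C$.

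Now extend the character by which $(F^\times)^n/C$ acts to a unitary character of $Z(F)$. This makes $\tau$ an irreducible representation of $\widetilde M(F)$. Let $\sigma^0$ be its restriction to $M^0(F)$. This representation is unitary and supercuspidal, and the coroots $\beta_k^\vee$ act as required. It has depth zero because the isogeny $\prod_iE_i^1\to M^0$ has degree prime to $p$ and so identifies the pro-$p$ radicals of parahoric subgroups.

To prove that $\sigma^0$ is irreducible, it suffices by Clifford theory to show that $\tau$ is not isomorphic to its twist by any nontrivial character \eqref{eq:characters}. Suppose that $\tau\simeq\tau\otimes\eta_1^{v_1}\eta_2^{v_2}$. For $i\notin H$ the representation $\tau_i$ is a character, so the twisting character must be trivial on $E_i^\times$. If $i\in N\cup\{a_1,a_2\}$, then the norm of $E_i$ is surjective, and so $i$ lies in neither $v_1$ nor $v_2$. If $i\in J_1\setminus\{a_1\}$, then the image of the norm is $\ker\eta_1$, and so $i\notin v_2$. Likewise $v_1$ avoids $J_2$. Hence $v_k\subseteq H\cup J_k$ and $a_k\notin v_k$. By (P3), both words are zero.

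It remains to compute the sign. Checking on $Z(F)$ and on $\prod_iE_i^\times$, we find that
\[
\tau(\theta_kg)=\eta_k\bigl(\nu_{a_k}(g)\bigr)\,\tau(g)\qquad\bigl(g\in\widetilde M(F)\bigr).
\]
The character $\eta_k^{u_k}$ is trivial on $M^0(F)$, and $\eta_k\circ\nu_i$ is trivial for $i\in J_k\setminus\{a_k\}$. So on $M^0(F)$ we have $\eta_k\circ\nu_{a_k}=\eta_k^{u_k\cap H}$. Let $A_k$ act by the operator $U_k$ of Lemma~\ref{lem:quaternion} on each factor indexed by $u_k\cap H$, and by the identity on the other factors. Then $A_k\sigma^0(g)A_k^{-1}=\sigma^0(\theta_kg)$. Since $u_1\cap u_2\subseteq H$, that lemma and (P4) give
\[
c(\sigma^0)=(-1)^{|u_1\cap u_2\cap w|}=-1.\qedhere
\]
\end{proof}

\subsection{Positive depth}
We recall the form of Yu's construction that we need. Its input consists of
\begin{itemize}
\item a tame twisted Levi sequence $M^0\subsetneq M^1\subsetneq\dots\subsetneq M^d=M$ with $Z(M^0)/Z(M)$ anisotropic,
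\item for $0\leq i<d$, an $M^{i+1}$-generic character $\phi_i$ of $M^i(F)$ of depth $r_i$, where $0<r_0<\dots<r_{d-1}$, and
\item an irreducible depth-zero supercuspidal representation $\sigma^0$ of $M^0(F)$.
\end{itemize}
By \cite[\S6]{MP96}, there is a vertex $x$ in the reduced building of $M^0$ such that $\sigma^0$ is compactly induced from an irreducible representation $\rho^0$ of the stabilizer of $x$. The space of $\rho^0$ is the space of vectors in $\sigma^0$ fixed by $M^0(F)_{x,0+}$.

\begin{fact}[{\cite[\S4, Theorem~15.1]{Yu01}, \cite{Fin21}}]\label{fact:Yu}
The groups $M^i$, the characters $\phi_i$, and the vertex $x$ canonically determine an open subgroup $\mathcal K$ of $M(F)$ and an isomorphism class of representations $\kappa$ of $\mathcal K$, with the following properties.
\begin{enumerate}
\item The representation $\kappa$ is a tensor product of characters and Weil--Heisenberg representations. Its dimension is a power of $p$, and $Z(M)(F)$ acts on it by $\prod_i\phi_i$.
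\item The representation $\rho^0$ inflates to $\mathcal K$, and $\cind_{\mathcal K}^{M(F)}(\rho^0\otimes\kappa)$ is irreducible and supercuspidal.
\end{enumerate}
\end{fact}

Genericity of $\phi_i$ means the following \cite[\S\S8--9]{Yu01}. On the $r_i$th Moy--Prasad subgroup, $\phi_i$ is represented by an $M^i$-invariant linear form $X$ on the Lie algebra of $M^i$ that satisfies two conditions.
\begin{enumerate}
\item[(GE1)] For every root $\gamma$ of $M^{i+1}$ that is not a root of $M^i$, the element $X(d\gamma^\vee(1))$ has valuation $-r_i$.
\item[(GE2)] Rescale $X$ by an element of valuation $r_i$ and reduce it modulo the maximal ideal. The stabilizer of the result in the absolute Weyl group of $M^{i+1}$ is the absolute Weyl group of $M^i$.
\end{enumerate}

\begin{lemma}\label{lem:generic}
The group $M^0$ of Section~\ref{sec:frames} is the first term of a sequence as above for which there are unitary generic characters $\phi_i$. We can arrange that $\theta_1$ and $\theta_2$ preserve every $M^i$ and every $\phi_i$, and that $\phi_i\circ\beta_k^\vee=1$.
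\end{lemma}

\begin{proof}
Let $j_0,\dots,j_{d-1}$ be the indices outside $I$. Let $M^i$ be the centralizer in $M$ of the images of the tori $E^1_{j_i},\dots,E^1_{j_{d-1}}$. By (P1), this agrees with our earlier definition when $i=0$. The inclusions are strict because $\alpha_{j_i}$ is a root of $M^{i+1}$ and not of $M^i$. The sequence is tame because $p$ is odd. The connected center of $M^0$ is isogenous to the product of that of $M$ and the anisotropic tori $E_{j_i}^1$.

Fix $i$ and put $\alpha:=\alpha_{j_i}$. This root is orthogonal to the coroots of $M^i$, so it extends to a character of $M^i$ over $\overline F$. The Galois group acts on it through the quadratic character attached to $E_{j_i}$. It therefore defines an $F$-homomorphism $\alpha\colon M^i\to E^1_{j_i}$.

Choose characters $\psi_i$ of the compact groups $E^1_{j_i}(F)$ with positive and strictly increasing depths $r_i$, and put $\phi_i:=\psi_i\circ\alpha$. The involutions $\theta_k$ fix the tori $E^1_{j_i}$ pointwise, and $\alpha$ is orthogonal to $\beta_k$. This gives the last assertion of the lemma.

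The character $\phi_i$ is represented by $X=y\,d\alpha$ for some $y\in E_{j_i}$ of valuation $-r_i$. A root $\gamma$ of $M^{i+1}$ is a root of $M^i$ precisely when $\langle\alpha,\gamma^\vee\rangle=0$. Otherwise this integer is $\pm1$ or $\pm2$, hence a unit. This proves (GE1).

For (GE2), normalize the long roots to have squared length $2$. The character lattice of a maximal torus is the weight lattice $\Lambda$ of $G$. For the types \eqref{types}, every nonzero element of $\Lambda$ has squared length at least $1$. If a Weyl group element $g$ satisfies $g\alpha-\alpha\in p\Lambda$, then $g\alpha=\alpha$, because $|g\alpha-\alpha|^2\leq8<p^2$. Finally, the stabilizer of $\alpha$ in the Weyl group of $M^{i+1}$ is generated by the reflections that it contains, and these generate the Weyl group of $M^i$.
\end{proof}

\begin{theorem}\label{thm:existence}
The group $M(F)$ has an anticommuting representation.
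\end{theorem}

\begin{proof}
Apply Fact~\ref{fact:Yu} to the data of Proposition~\ref{prop:depthzero} and Lemma~\ref{lem:generic}, and put $\sigma:=\cind_{\mathcal K}^{M(F)}(\rho^0\otimes\kappa)$. The central character of $\sigma$ is unitary and pulls back along $\beta_k^\vee$ to $\eta_k$.

Each $\theta_k$ is trivial on the derived subgroup of $M^0$, so it fixes $x$. The operators $A_k$ for $\sigma^0$ therefore preserve the space of $\rho^0$. Hence $\rho^0$ is invariant and $c(\rho^0)=-1$.

Since $\theta_k$ also preserves the $M^i$ and the $\phi_i$, it preserves $\mathcal K$ and the isomorphism class of $\kappa$. The representation $\rho^0\otimes\kappa$ is irreducible because its compact induction is, and so $\kappa$ is irreducible too. As $\kappa$ has odd dimension, Lemma~\ref{lem:sign} shows that $\sigma$ is invariant and that
\[
c(\sigma)=c(\rho^0)\,c(\kappa)=-1.\qedhere
\]
\end{proof}

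\begin{remark}
The roots $\beta_k$ are long in all our patterns, so $\theta_k$ is trivial on the derived subgroup of $M$. The operators $A_k$ for $\sigma$ thus act on each of its spaces of Whittaker functionals. Anticommuting invertible operators cannot act on a line, so $\sigma$ is not generic. This agrees with the triviality of the $R$-group cocycle in the generic case.
\end{remark}

\section{The Bernstein block}\label{sec:block}
In this section we prove Theorem~\ref{intro:block}. Let $\sigma$ be an anticommuting representation of $M(F)$ and let $\fs$ be the inertial class of $(M,\sigma)$. We write $[\sigma\chi]$ for the point of $T^\fs/W^\fs$ defined by $\chi\in\Xnr(M)$. The fiber of $\Sc$ over this point consists of the irreducible subquotients of $I_P(\sigma\chi)$.

The group $W(M)$ acts faithfully on the Lie algebra of $\Xnr(M)$. So the unitary $\chi$ for which $\sigma\chi$ has trivial stabilizer are Zariski dense in $\Xnr(M)$. We call them \mathdef{regular}. For regular $\chi$, the representation $I_P(\sigma\chi)$ is irreducible by Fact~\ref{fact:HC}.

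\subsection{Failure of the extended quotient conjecture}
Let $\mathcal R\subseteq T^\fs/W^\fs$ be the set of points whose fiber under $\Sc$ has more than one element.

\begin{theorem}\label{thm:quotient}
The set $\mathcal R$ is not closed, even in the analytic topology. There is no bijection $\mu\colon T^\fs\eq W^\fs\to\Irr^\fs(G)$ for which $\Sc\circ\,\mu$ is a finite morphism.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:reducibility}, the point $[\sigma\chi_t]$ lies in $\mathcal R$ for small $t\neq0$ but not for $t=0$. This proves the first claim.

Suppose that $\mu$ exists and put $f:=\Sc\circ\,\mu$. Write $T^\fs\eq W^\fs=(T^\fs/W^\fs)\sqcup Y$. The restriction of $f$ to $T^\fs/W^\fs$ is a finite endomorphism of an irreducible normal variety, and is therefore surjective. Its fiber over $[\sigma\chi]$ is a single point for every regular $\chi$. Hence it is birational, and so it is an isomorphism. It follows that $\mathcal R=f(Y)$. This set is closed because $f$ is finite, a contradiction.
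\end{proof}

\subsection{Morita equivalence}\label{sec:morita}
Call a $\bbC$-algebra $\mathcal A$ \mathdef{generically split} if its center $\mathcal Z$ is a domain and $\mathcal A\otimes_{\mathcal Z}\operatorname{Frac}(\mathcal Z)$ is a matrix algebra over $\operatorname{Frac}(\mathcal Z)$.

By an \mathdef{extended affine Hecke algebra} we mean a crossed product $\mathcal H\rtimes\Gamma$. Here $\mathcal H$ is an affine Hecke algebra and $\Gamma$ is a finite group of automorphisms of its based root datum that preserve the parameters. Such an algebra is generically split. Indeed, let $T$ and $W$ be the torus and the finite Weyl group of $\mathcal H$. By \cite[Proposition~5.2]{Lus89}, localizing $\mathcal H\rtimes\Gamma$ at the nonzero central elements gives $\bbC(T)\rtimes(W\rtimes\Gamma)$. This is a matrix algebra over $\bbC(T)^{W\rtimes\Gamma}$ by Galois theory.

\begin{theorem}\label{thm:morita}
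The Bernstein block of $\fs$ is not equivalent to the category of modules over a generically split algebra.
\end{theorem}

\begin{proof}
Suppose that it is. The equivalence identifies the center of the algebra with the center $\mathcal Z=\mathcal O(T^\fs/W^\fs)$ of the block. Let $L_0$ be the fraction field of $\mathcal Z$ and let $L\supseteq L_0$ be the function field of $\Xnr(M)$.

Consider the objects of the block equipped with an action of $L_0$ extending that of $\mathcal Z$. By our assumption, they are the direct sums of copies of a single simple object $V$, whose endomorphism ring is $L_0$. The same holds over $L$, with simple object $V\otimes_{L_0}L$.

Let $\mathcal I$ be the $L$-vector space of rational sections $\chi\mapsto h_\chi\in I_P(\sigma\chi)$. The ring $\mathcal Z$ acts on $\mathcal I$ through its inclusion in $L$. An $L$-linear $G(F)$-endomorphism of $\mathcal I$ specializes at all $\chi$ in a nonempty Zariski-open set, since $\mathcal I$ is finitely generated. It is scalar at the regular $\chi$ in that set, and so it is scalar. Therefore $\mathcal I\simeq V\otimes_{L_0}L$, and
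\[
\mathcal L:=\Hom_{G(F)}(V,\mathcal I)
\]
is one-dimensional over $L$.

Define $G(F)$-equivariant operators $R_k$ on $\mathcal I$ by
\[
(R_kh)_{s_k\chi}:=R(n_k,A_k;\chi)\,h_\chi.
\]
The operator $R_k$ is semilinear for the automorphism $s_k$ of $L$, and $R_1R_2=-R_2R_1$ by \eqref{eq:cocycle}. The element $n_k^2$ is central in $M$ and has finite order, so every unramified character is trivial on it. Hence $R_k^2$ is a constant, which we may take to be $1$ after rescaling $A_k$.

These operators act on $\mathcal L$ by composition. By Hilbert's Theorem~90, there is a nonzero $e\in\mathcal L$ with $R_1e=e$. Write $R_2e=fe$ with $f\in L^\times$. The relations $R_1R_2=-R_2R_1$ and $R_2^2=1$ become
\[
s_1(f)=-f\qquad\text{and}\qquad f\cdot s_2(f)=1.
\]

Let $\Delta\subseteq\Xnr(M)$ be the identity component of the fixed locus of $s_1$. It is a prime divisor, stable under $s_2$, and $s_1$ acts by $-1$ on its normal bundle. The first equation forces $f$ to have odd order along $\Delta$. The second forces $f$ to have order zero along $\Delta$. This is a contradiction.
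\end{proof}

\appendix
\section{Table of patterns}\label{sec:tables}
Table~\ref{table} lists a pattern for each type in \eqref{types}, together with the words $u_1$ and $u_2$. In the first two rows, a string of digits stands for the set of those digits. Conditions (P2) and (P4) can be read from the table. Below we describe the frames and codes and verify (P1) and (P3).

\begin{table}[h]
\caption{Patterns}\label{table}
\begin{tabular}{cccccccccc}\toprule
Type&$H$&$N$&$J_1$&$J_2$&$a_1$&$a_2$&$u_1$&$u_2$&$w$\\\midrule
$E_8$&$12$&$\varnothing$&$347$&$568$&$4$&$6$&$1234$&$1256$&$1357$\\
$E_7$&$7$&$\varnothing$&$125$&$346$&$2$&$4$&$127$&$347$&$1357$\\
$B_n$&$\{n\}$&$\varnothing$&$\{1,3,\dots,n-2\}$&$\{2,4,\dots,n-1\}$&$3$&$6$&$H\cup J_1$&$H\cup J_2$&$\{1,2,n\}$\\
$D_n$&$\{1\}$&$\{2\}$&$\{3,5,\dots,n-1\}$&$\{4,6,\dots,n\}$&$5$&$8$&$H\cup J_1$&$H\cup J_2$&$\{1,2,3,4\}$\\\bottomrule
\end{tabular}
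\end{table}

\subsection{Exceptional groups}
Let $\mathcal C$ be the extended Hamming code, generated by $1234$, $1256$, $1278$, and $1357$. It is self-dual, and its nonzero words have four or eight elements. In the classical construction of the $E_8$ lattice from this code \cite{CS99}, the vectors $\alpha_1,\dots,\alpha_8$ are orthogonal of squared length $2$. The lattice consists of the vectors $\frac12\sum_ix_i\alpha_i$ with $x\in\bbZ^8$ and $x\bmod2\in\mathcal C$. Its roots are
\[
\pm\alpha_i\qquad\text{and}\qquad\tfrac12\sum_{i\in c}\pm\alpha_i\quad(c\in\mathcal C,\ |c|=4).
\]
Thus (P1) says that $I$ contains no four-element word of $\mathcal C$.

\subsubsection{Type \texorpdfstring{$E_8$}{E8}}
Here $C=C^\perp=\mathcal C$. The set $I=1246$ is not in $\mathcal C$, since it differs from $1234$ in only two places. This proves (P1). Two four-element subsets of a five-element set differ in at most two places, so each $H\cup J_k$ contains at most one nonzero word of $\mathcal C$. This proves (P3).

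\subsubsection{Type \texorpdfstring{$E_7$}{E7}}
The root lattice is the orthogonal complement of $\alpha_8$ in the $E_8$ lattice, and the frame is $\alpha_1,\dots,\alpha_7$. So $C$ consists of the words of $\mathcal C$ that omit $8$, and $C^\perp$ is obtained by deleting $8$ from every word of $\mathcal C$. In particular, $127$ and $347$ lie in $C^\perp$, and distinct words of $C^\perp$ differ in at least three places. Condition (P1) holds because $I$ has three elements. Two subsets of a four-element set, each with at least three elements, differ in at most two places. This proves (P3).

\subsection{Spin groups}
In the standard coordinates, let
\[
\alpha_{2j-1}:=e_{2j-1}-e_{2j},\qquad\alpha_{2j}:=e_{2j-1}+e_{2j}\qquad(2j\leq n).
\]
In type $B_n$, where $n$ is odd, also let $\alpha_n:=e_n$. Partition the indices into the pairs $\{2j-1,2j\}$, together with the singleton $\{n\}$ in type $B_n$, and call these sets the parts.

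In both types the coroot lattice consists of the integer vectors with even sum. Hence $C$ consists of the unions of an even number of parts. It follows that $C^\perp$ consists of the words whose intersections with the parts all have the same parity. Each set $H\cup J_k$ meets every part in exactly one element, which proves (P3).

The roots indexed by $I$ are $e_3-e_4$, $e_5+e_6$, and $e_n$ in type $B_n$. They are $e_1\pm e_2$, $e_5-e_6$, and $e_7+e_8$ in type $D_n$. In neither case does their span contain any root other than these and their negatives, which proves (P1).

\begin{thebibliography}{ABPS17c}

\bibitem[AFO]{AFO}
J.~D. Adler, J.~Fintzen, and K.~Ohara, \emph{A depth-zero principal-series block whose Hecke algebra has a non-trivial two-cocycle}, preprint.

\bibitem[AP19]{AP19}
J.~D. Adler and D.~Prasad, \emph{Multiplicity upon restriction to the derived subgroup}, Pacific J. Math. \textbf{301} (2019).

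\bibitem[Art89]{Art89}
J.~Arthur, \emph{Intertwining operators and residues I. Weighted characters}, J. Funct. Anal. \textbf{84} (1989).

\bibitem[Art93]{Art93}
J.~Arthur, \emph{On elliptic tempered characters}, Acta Math. \textbf{171} (1993).

\bibitem[ABP07]{ABP07}
A.-M. Aubert, P.~Baum, and R.~Plymen, \emph{Geometric structure in the representation theory of $p$-adic groups}, C. R. Math. Acad. Sci. Paris \textbf{345} (2007).

\bibitem[ABPS14]{ABPS14}
A.-M. Aubert, P.~Baum, R.~Plymen, and M.~Solleveld, \emph{Geometric structure in smooth dual and local Langlands conjecture}, Jpn. J. Math. \textbf{9} (2014).

\bibitem[ABPS17a]{ABPS17a}
A.-M. Aubert, P.~Baum, R.~Plymen, and M.~Solleveld, \emph{Conjectures about $p$-adic groups and their noncommutative geometry}, Around Langlands correspondences, Contemp. Math. \textbf{691}, 2017.

\bibitem[ABPS17b]{ABPS17b}
A.-M. Aubert, P.~Baum, R.~Plymen, and M.~Solleveld, \emph{Hecke algebras for inner forms of $p$-adic special linear groups}, J. Inst. Math. Jussieu \textbf{16} (2017).

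\bibitem[ABPS17c]{ABPS17c}
A.-M. Aubert, P.~Baum, R.~Plymen, and M.~Solleveld, \emph{The principal series of $p$-adic groups with disconnected center}, Proc. Lond. Math. Soc. \textbf{114} (2017).

\bibitem[BP02]{BP02}
J.~Brodzki and R.~Plymen, \emph{Complex structure on the smooth dual of $\GL(n)$}, Doc. Math. \textbf{7} (2002).

\bibitem[CL14]{CL14}
K.~F. Chao and W.-W. Li, \emph{Dual $R$-groups of the inner forms of $\SL(N)$}, Pacific J. Math. \textbf{267} (2014).

\bibitem[CS99]{CS99}
J.~H. Conway and N.~J.~A. Sloane, \emph{Sphere packings, lattices and groups}, third ed., Springer, 1999.

\bibitem[Fin21]{Fin21}
J.~Fintzen, \emph{On the construction of tame supercuspidal representations}, Compos. Math. \textbf{157} (2021).

\bibitem[Hei11]{Hei11}
V.~Heiermann, \emph{Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques}, Selecta Math. \textbf{17} (2011).

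\bibitem[Her93]{Her93}
R.~A. Herb, \emph{Elliptic representations for $\mathrm{Sp}(2n)$ and $\mathrm{SO}(n)$}, Pacific J. Math. \textbf{161} (1993).

\bibitem[Kal]{Kal}
T.~Kaletha, \emph{Supercuspidal $L$-packets}, arXiv:1912.03274.

\bibitem[Key87]{Key87}
C.~D. Keys, \emph{$L$-indistinguishability and $R$-groups for quasisplit groups: unitary groups in even dimension}, Ann. Sci. \'Ecole Norm. Sup. \textbf{20} (1987).

\bibitem[Kne65]{Kne65}
M.~Kneser, \emph{Galois-Kohomologie halbeinfacher algebraischer Gruppen \"uber $\mathfrak p$-adischen K\"orpern I, II}, Math. Z. \textbf{88}, \textbf{89} (1965).

\bibitem[LL79]{LL79}
J.-P. Labesse and R.~P. Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. \textbf{31} (1979).

\bibitem[Lus89]{Lus89}
G.~Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem[Mou17]{Mou17}
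A.~Moussaoui, \emph{Proof of the Aubert--Baum--Plymen--Solleveld conjecture for split classical groups}, Around Langlands correspondences, Contemp. Math. \textbf{691}, 2017.

\bibitem[MP96]{MP96}
A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996).

\bibitem[Sil79]{Sil79}
A.~J. Silberger, \emph{Introduction to harmonic analysis on reductive $p$-adic groups}, Mathematical Notes \textbf{23}, Princeton University Press, 1979.

\bibitem[Sol22]{Sol22}
M.~Solleveld, \emph{Endomorphism algebras and Hecke algebras for reductive $p$-adic groups}, J. Algebra \textbf{606} (2022).

\bibitem[Yu01]{Yu01}
J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001).

\end{thebibliography}

\end{document}
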